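\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}

\let\pa=\partial
\newcommand{\uu}{\mathbf u}
\newcommand{\nn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bA}{\mathbf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\BP}{\mathbb P}
\newcommand{\BR}{\mathbb R}
\newcommand{\BT}{\mathbb T}
\newcommand{\rD}{\mathrm D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfs}{\mathsf s}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

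\title[Blow-up near shear flows]{Finite-time blow-up near every shear flow for the inhomogeneous Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the unforced two-dimensional inhomogeneous Euler equations in a periodic channel. We prove that every smooth shear flow with a smooth positive density, including Couette flow with constant density, is a limit in $C^\infty$ of smooth data whose solutions blow up in finite time. Hence global existence for small perturbations fails in every Sobolev space. We also prove that no nonconstant shear flow is Lyapunov stable in any $L^p$ norm of the vorticity, however smooth the perturbation.
\end{abstract}

\maketitle

\section{Introduction}

An ideal incompressible fluid of variable density in the channel $\Omega=\BT_{2\pi}\times[-1,1]$ is governed by
\begin{equation}\label{euler}
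\left\{\begin{aligned}
\pa_t\rho+\uu\cdot\nabla\rho&=0,\\
\rho(\pa_t\uu+\uu\cdot\nabla\uu)+\nabla P&=0,\\
\nabla\cdot\uu&=0,\\
u_2(t,x,\pm1)&=0.
\end{aligned}\right.
\end{equation}
Smooth data with $\rho>0$ generate a unique smooth solution on a maximal interval $[0,T^*)$; see \cite{BV}. For constant density the vorticity $\omega=\pa_xu_2-\pa_yu_1$ is transported and $T^*=\infty$. For variable density, vorticity is produced wherever $\nabla\rho$ and $\nabla P$ are not parallel.

Every shear flow $\uu=(U(y),0)$, $\rho=\bar\rho(y)$ is a steady state, and mixing near such a state can keep the solution smooth forever. Extending the inviscid damping theorem of Bedrossian and Masmoudi \cite{BM}, Chen, Wei, Zhang and Zhang \cite{CWZZ} proved global existence and damping near Couette flow on $\BT\times\BR$. W.~Zhao \cite{Zhao} did so near stable monotonic shear flows in the finite channel. Both theorems need Gevrey perturbations. Q.~Zhao and W.~Zhao \cite{ZZ} showed that traveling waves obstruct damping below the regularity $H^{5/2}\times H^{3/2}$ for $(\uu,\rho)$, and that under a spectral condition there are no such waves above it. They pointed out two open problems: global existence for perturbations in any Sobolev space, and stability of Arnold's type \cite{Arnold,AHMR}.

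Singularities in related equations have recently been constructed by the multiscale method of C\'ordoba and Mart\'inez-Zoroa \cite{CM}. For the inhomogeneous Euler equations with a force of limited H\"older regularity, this was done by C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM}. Blow-up from smooth data without a force was obtained for the three-dimensional Euler equations in \cite{OpenAI} (see also \cite{ABC,Zheng}), and then for the Boussinesq and axisymmetric Euler equations in \cite{CHX,SWZ}. These constructions start from a background that amplifies short waves. A shear flow has constant pressure and amplifies them at most algebraically, so it does not supply such a background.

This paper answers both questions of \cite{ZZ} in the negative. We show that
\begin{itemize}
\item[1.] perturbations that are small in any prescribed $C^N$ norm can change the vorticity of a shear flow by an amount of order one;
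\item[2.] such perturbations can produce a singularity in finite time.
\end{itemize}

\subsection{Main results}
Throughout, $U,\bar\rho\in C^\infty([-1,1])$ and $\bar\rho>0$. Initial data are smooth on $\Omega$, with $\rho_0>0$ and with $\uu_0$ divergence free and tangent to the walls.

\begin{thm}\label{thm:blowup}
For every $N\ge1$ and $\varepsilon>0$ there are data $(\rho_0,\uu_0)$ with
\begin{equation}\label{close}
\|\uu_0-(U,0)\|_{C^N(\Omega)}+\|\rho_0-\bar\rho\|_{C^N(\Omega)}\le\varepsilon
\end{equation}
for which the smooth solution of \eqref{euler} has a finite lifespan $T^*$. If $U$ is not constant and $\varepsilon\le\varepsilon_0(U,\bar\rho,N)$, the data can be chosen so that $T^*\le\varepsilon^{-50}$.
\end{thm}

We add a few comments.
\begin{itemize}
\item No monotonicity or spectral condition is imposed. The theorem covers the flows that are asymptotically stable by \cite{Zhao}, and those near which \cite{ZZ} excludes traveling waves.
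\item The exponent $50$ is not optimal, but it is independent of $N$. Additional finite regularity therefore does not improve the order of the lifespan beyond a fixed power.
\item The theorem of \cite{Zhao} also assumes that the perturbations of vorticity and density vanish near the walls. We do not impose this, although the singularity mechanism operates in the interior. We do not determine the critical Gevrey class or the exact blow-up time.
\end{itemize}

For constant density, Couette flow is stable in every $L^p$ norm of the vorticity, and Arnold's method gives $L^2$ stability of many other shear flows. The second theorem shows that none of this survives when the density may be perturbed.

\begin{thm}\label{thm:arnold}
Let $U$ be nonconstant. There is $c_*>0$ such that, for every $N\ge1$ and $\varepsilon>0$, some smooth solution of \eqref{euler} on an interval $[0,T]$ satisfies \eqref{close} and
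$$\|\omega(T)+U'\|_{L^1(\Omega)}\ge c_*.$$
For each $p>2$ one can instead obtain $\|\omega(T)\|_{L^p(\Omega)}\ge1/\varepsilon$.
\end{thm}

\subsection{Idea of proof}
We use particle labels $\alpha=(z,y)\in\Omega$, and a dot denotes $\pa_t$ at a fixed label. We write $a\wedge b=a_1b_2-a_2b_1$, $a^\perp=(-a_2,a_1)$ and $\{f,g\}=\nabla f\wedge\nabla g$. The Leray projection is $\BP$.

A \emph{path} is a smooth map $X(t,\alpha)$, defined for $0\le t\le T$ with $T\ge1$, such that $X(0)=\id$ and $X_2=\pm1$ on $y=\pm1$. Given $\rho_0$, put
$$F=\nabla X,\qquad g=\nabla\log\rho_0,\qquad \CR(X)=\big(\BP(\rho_0F^T\ddot X),\ \det F-1\big).$$
A path with $\CR(X)=0$ is called a \emph{flow}. Flows are exactly the particle maps of smooth solutions of \eqref{euler}. We also set
\begin{equation}\label{H}
H=\rho_0^{-1}\nabla(\rho_0\ddot X)F^{-1}=(\ddot F+\ddot X\otimes g)F^{-1}.
\end{equation}
For a flow, $H$ is the symmetric matrix $-\rho^{-1}\nabla^2P$ along the particles. A path is \emph{$c$-coercive} if
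$$\int_0^T\big(|\dot Y|^2+HY\cdot Y\big)\,dt\ge c\int_0^T|\dot Y|^2dt\qquad\text{for all }\alpha\in\Omega,\ Y\in H_0^1(0,T;\BR^2).$$
This property passes to shorter time intervals. A path is \emph{bounded by $L$ up to order $m$} if
$$T+\|X-\id\|_{C^m([0,T]\times\Omega)}+\|\rho_0\|_{C^m}+\|1/\rho_0\|_{L^\infty}\le L.$$
The following statement is proved in the Appendix.

\begin{prop}\label{prop:correct}
For every $s$ there are $s'$ and $C$ with the following property. Let $\tilde X$ be a $c$-coercive path, $c\ge\frac14$, bounded by $L\ge C$ up to order $s'$, with $\|\CR(\tilde X)\|_{C^{s'}}\le L^{-C}$. Then there is a $(c-1/L)$-coercive flow $X$, with the same $\rho_0$, such that $\|X-\tilde X\|_{C^s}\le1/L$. Moreover, for every $m$,
\begin{equation}\label{allorders}
\|X-\id\|_{C^m}\le\big(L+\|\rho_0\|_{C^{m'}}\big)^{C_m},
\end{equation}
where $m'$ and $C_m$ depend only on $s$ and $m$.
\end{prop}

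The correction is found from a boundary value problem in time, and it changes the initial velocity slightly. This device is due to \cite{OpenAI}, as is the use of sawtooth profiles to keep a one-sided bound on the pressure Hessian. Nonlinear versions in Gevrey classes appear in \cite{SWZ}. In Proposition \ref{prop:correct} all losses are polynomial, also in the length of the time interval. This allows us to use it on the long time scale of mixing.

\subsubsection{Leaving the shear flow}
The shear flow carrying an arbitrary density is an exact solution with constant pressure. A small density perturbation is sheared into thin layers. When a Fourier mode of the velocity passes through its critical time, it produces a short pressure pulse. Acting on the layers, this pulse creates a mode with a later critical time and a much larger amplitude. Such echo chains go back to \cite{Bed,DM}; see also \cite{DZ,Zil}. In Section \ref{sec:echo} we use them as controls. We prescribe the last pulse and cancel every unwanted echo by an earlier, weaker one. The last pulse then produces a prescribed vorticity of order one or larger. This proves Theorem \ref{thm:arnold}.

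\subsubsection{The cascade}
A short wave grows quickly in an unstably stratified region, provided that the local shear nearly vanishes for a while. In Section \ref{sec:blowup} we choose the last pulse so that the accumulated shear along some particles follows the cubic $\tau^2(1-\tau)$. For a suitable particle, the wave that grows there has an amplitude with a nearly degenerate critical point. It therefore reproduces the same cubic on a much shorter interval, and the construction can be repeated.

The aim of making the vorticity of a wave return to zero is taken from \cite{AB,CHX}. The expansion of each wave and the final limiting argument follow \cite{OpenAI}. Smoothing between steps and slowly increasing the order of regularity are also used in \cite{ABC}.

\section{The instability of the shear flow}\label{sec:echo}

Fix $N\ge1$ and a nonconstant $U$. By reflection in $x$, scaling of time and Galilean invariance, we may assume $U(y_0)=0$ and $U'(y_0)=1$ for some $y_0\in(-1,1)$. Fix a closed interval $J\subset(-1,1)$ around $y_0$ on which $\frac12\le U'\le2$. Fix $\chi\in C_c^\infty(J)$ with $0\le\chi\le1$ and $\chi(y_0)=1$.

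\subsection{Perturbation of the density}
Let $T$ be large and put
$$\epsilon=T^{-1/20},\qquad \kappa=\lfloor T^{1/(40N)}\rfloor,\qquad\text{so that }\epsilon\kappa^2\le1.$$
In this section, $a\lesssim b$ and $a=O(b)$ mean $|a|\le(\log T)^Cb$ for large $T$. The exponent may depend on the number of derivatives and of iterations, which will be independent of $T$.

Let $\nu\in(0,\frac12]$, $\nu'\in(0,1]$ and $B>0$ be parameters with $1/\nu,\,1/\nu',\,B,\,1/B\lesssim1$. Set $d=\lceil(\log T)^2/(\nu\nu')\rceil$, $D=d\log T$, and
$$Q(x)=\sum_{0<|l|\le d}(1-\nu)^{|l|}e^{ilx},\qquad R(x)=\sum_{|l|\le d}(1-\nu')^{|l|}e^{ilx}.$$
Up to errors smaller than every power of $T$, both $1+Q$ and $R$ are Poisson kernels. In particular,
\begin{equation}\label{poisson}
Q\ge-1,\qquad |Q|\le Q(0),\qquad Q(0)\ge\frac1{2\nu},\qquad 0<R\le R(0).
\end{equation}
Up to such errors, $1/R$ is a trigonometric polynomial of degree at most one, with coefficients $O(1)$.

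A \emph{pulse} is a finite real combination
$$\bA(s)=\sum_lc_l\,\ba(s-l\varsigma),\qquad \ba(s)=\frac{(1,-s)}{(1+s^2)^2}.$$
The step $\varsigma>0$ and the set of integers $l$ are independent of $T$, and the $c_l$ are bounded. With $Q^{(-1)}$ the primitive of $Q$ of mean zero, we take
\begin{equation}\label{rho0}
\rho_0=\bar\rho(y)(1+\epsilon r),\qquad r=-Q^{(-1)}(\kappa z)R(\kappa\varsigma U(y)).
\end{equation}
Then $\|\rho_0-\bar\rho\|_{C^N}\lesssim T^{-1/40}$. Put $\delta=B/(\epsilon TQ(0)^2R(0))$ and $\mu=\delta/\epsilon\lesssim T^{-9/10}$. Define
\begin{align}
\Xi&=\delta\chi(y)\sum_lc_l\,Q\big(\kappa z+\kappa(T+l\varsigma)U\big)\,\ba\big(U'(t-T-l\varsigma)\big),\label{Xi}\\
\bE&=\epsilon TU'Q(\kappa z)R(\kappa\varsigma U)\,\Xi.\label{E}
\end{align}
Eulerian derivatives along a flow are denoted by $\rD_1f=\{f,X_2\}$ and $\rD_2f=\{X_1,f\}$.

\begin{prop}\label{prop:echo}
Let $T'\in[T,T+1]$, and suppose that the negative part of $E_2$ satisfies
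\begin{equation}\label{onesided}
\sup_\alpha\int_0^{T'}(T'-t)(E_2)_-\,dt\le\frac18.
\end{equation}
For large $T$ there is a $\frac34$-coercive flow on $[0,T']$ with density \eqref{rho0}. It is bounded by $T^{C_m}$ up to every order $m$, and
$$\|\uu_0-(U,0)\|_{C^N}\le1/T,\qquad |X_2-y|\le1/\kappa.$$
Along every particle, for $T-1\le t\le T'$,
\begin{align}
(\rD_2\log\rho_0)\big|_{t=T}\,\ddot X&=\bE+O(1/\kappa),\label{out1}\\
\nabla\uu&=\Big(U'(y)-\int_{-\infty}^tE_1\,dt'\Big)e_1\otimes e_2+O(1/\kappa).\label{out2}
\end{align}
The same error bounds hold after two time derivatives.
\end{prop}

\subsection{Modes and their sizes}
On $[0,T+1]$ we look for a path
$$\tilde X=\big(z+tU+\xi_1/\kappa,\ y+\xi_2/\kappa\big)$$
with pressure $p/\kappa^2$. Let
$$\pa_1=\kappa^{-1}\pa_z,\qquad \pa_2=\kappa^{-1}(\pa_y-tU'\pa_z),\qquad [f,g]=\pa_1f\,\pa_2g-\pa_2f\,\pa_1g.$$
The Euler equations become $\CL+\CN=0$, where
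\begin{align*}
\CL(\xi,p)&=\big(\rho_0\ddot\xi_1+\pa_1p,\ \rho_0\ddot\xi_2+\pa_2p,\ \pa_1\xi_1+\pa_2\xi_2\big),\\
\CN(\xi,p)&=\big([p,\xi_2],\ [\xi_1,p],\ [\xi_1,\xi_2]\big).
\end{align*}
More precisely, if $\CL+\CN=(f_1,f_2,h)$, then $\CR(\tilde X)=\big(\BP(\kappa^{-1}F^Tf-\kappa^{-2}h\nabla p),h\big)$. We write $\bar\CL$ for $\CL$ with $\bar\rho$ in place of $\rho_0$. The difference $\epsilon\bar\rho r\ddot\xi$ is called the \emph{density term}.

All unknowns will be real sums of modes $f_\nn(t,y)\mathsf e_\nn$, where
$$\nn=(k,j,n)\in\mathbb Z^3,\qquad \mathsf e_\nn=e^{i\kappa(kz+\eta_\nn U(y))},\qquad \eta_\nn=jT+n\varsigma.$$
Each iteration below at most doubles the range of $\nn$ and adds a fixed multiple of $d$. Thus $|\nn|\le D$ throughout. Amplitudes vanish for $t\le T/(4D)$ and are supported in $y\in J$. The only exception is $p_{\mathbf 0}$, which enters the equations only through the compactly supported function $\pa_yp_{\mathbf0}$.

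On the amplitude of the mode $\nn$,
$$\pa_1=ik,\qquad \pa_2=im+\kappa^{-1}\pa_y,\qquad m=U'(y)(\eta_\nn-kt).$$
We put $\lambda=(k^2+m^2)^{1/2}$ and $\ell=T+2-t$. For $k\ne0$ the critical time is $t_\nn=\eta_\nn/k$, and we set
$$I_\nn=\{t:\ |t-jT/k|\le T/(4D^2)\}.$$
For $k=0$, let $I_\nn$ be empty if $j\ne0$, and the whole time interval if $j=0$. Then $|m|\gtrsim T$ outside the middle half of $I_\nn$.

A mode is \emph{interior} if $0<j/k<1$, and \emph{final} if $j=k\ne0$. For an interior mode, $\ell\gtrsim T$ up to the end of $I_\nn$. For a final mode, $\lambda\lesssim\ell\lesssim\lambda$. For all other modes with $k\neq0$, the interval $I_\nn$ does not meet $[T/(4D),T+1]$.

On a given set of times, we write $f\in\gamma\CB$ if
$$\sup_y\int\ell\,|\pa_t^a\pa_y^bf|\,dt\lesssim\gamma\qquad\text{for all }a,b\ge0.$$
We write $f\in\gamma\CA$ if $\ddot f\in\gamma\CB$ and $|\pa_y^bf|+\ell|\pa_t^a\pa_y^b\dot f|\lesssim\gamma$ for all $a,b$. For amplitudes on the whole interval, the first of these conditions implies the second. Since $\int\ell^{-1}dt\lesssim1$, we have $\CA\cdot\CA\subset\CA$ and $\CA\cdot\CB\subset\CB$.

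\begin{Def}
A pair $(\xi,p)$ is a \emph{field of size $\gamma$} if, in every mode, $\xi\in\gamma\CA$ and $p\in\gamma\CB$, and
$$\xi_2\in T^{-1/2}\gamma\CA,\qquad p\in T^{-1/2}\gamma\CB\qquad\text{outside }I_\nn.$$
A triple $(f_1,f_2,h)$ is an \emph{error of size $\gamma$} if, in every mode,
$$f_1\in\gamma\CB,\qquad f_2\in T^{1/2}\gamma\CB,\qquad h\in T^{1/2}\gamma\CA,$$
and if on $I_\nn$ we have $h\in\gamma\CA$ and $f_2\in\gamma\CB$. For interior modes the last condition is relaxed to $f_2\in\epsilon^{-1}\gamma\CB$.
\end{Def}

A bracket can cost a factor $T$. The point of the definition is that only $T^{1/2}$ is lost.

\begin{lem}\label{lem:quad}
The bilinear form associated with $\CN$ maps fields of sizes $\gamma,\gamma'$ to an error of size $T^{1/2}\gamma\gamma'$.
\end{lem}

\begin{proof}
The amplitude of $[f\mathsf e_\nn,f'\mathsf e_{\nn'}]$ is
$$-(k\eta_{\nn'}-k'\eta_\nn)U'ff'+i\kappa^{-1}(kf\pa_yf'-k'f'\pa_yf).$$
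If $kj'=k'j$, its coefficients are $O(1)$ and the claim is immediate. Otherwise they are $O(T)$, and the sets $I_\nn$, $I_{\nn'}$, $I_{\nn+\nn'}$ are pairwise disjoint. In $[p,\xi_2]$ at least one factor then gains $T^{-1/2}$ at each time. The other two components are allowed the size $T\gamma\gamma'$ outside $I_{\nn+\nn'}$. On $I_{\nn+\nn'}$ their factor $p$ or $\xi_2$ gains $T^{-1/2}$.
\end{proof}

\subsection{The linearized problem}
Consider a mode with $k\ne0$. Given a source $f=(f_1,f_2)$ and an amplitude $\psi$, put
\begin{equation}\label{stream}
\xi=(-\pa_2\psi,\pa_1\psi),\qquad p=-\frac{f_1+\bar\rho\ddot\xi_1}{ik},\qquad G=ikf_2-imf_1.
\end{equation}
The first and third components of $\bar\CL(\xi,p)+(f,0)$ vanish. The second equals
\begin{equation}\label{second}
\frac{G-\bar\rho\,\pa_t(\lambda^2\dot\psi)}{ik}+\kappa^{-1}\Big(\pa_yp+\frac mk\bar\rho\,\pa_y\ddot\psi\Big).
\end{equation}
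Write $\psi\in\gamma\Psi$ if $\dot\psi,\lambda\ddot\psi\in\gamma\CB$. If this holds and $f_1\in\gamma\CB$, then $\xi\in\gamma\CA$ and $p\in\gamma\CB$, and the last term of \eqref{second} lies in $\kappa^{-1}\gamma\CB$. For an interior mode define
$$\Theta_\nn(y)=\int_0^{t_\nn}G\,dt.$$

\begin{lem}\label{lem:ode}
Let $G/\lambda\in\gamma\CB$. If the mode is interior, assume also that $\Theta_\nn$ and its derivatives are $O(\gamma/T)$. Then the solution of $\bar\rho\,\pa_t(\lambda^2\dot\psi)=G$ that vanishes for small $t$ lies in $\gamma\Psi$. The hypotheses hold in particular if $G\in\gamma\CB$.
\end{lem}

\begin{proof}
If the mode is not interior, then
$$\int_{t'}^{T+1}\ell\lambda^{-2}dt\lesssim\frac{\ell(t')}{\lambda(t')}\qquad\text{for }t'\ge T/(4D).$$
Fubini's theorem, applied to $\bar\rho\lambda^2\dot\psi=\int_0^tG$, bounds $\int\ell|\dot\psi|$. If the mode is interior, write $\bar\rho\lambda^2\dot\psi=\Theta_\nn+\int_{t_\nn}^tG$. The same inequality holds for $t'\ge t_\nn$. For $t'\le t_\nn$ it holds with the integral taken over $[0,t']$. The constant term is handled by $\int\ell\lambda^{-2}dt\lesssim T$.

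The equation then bounds $\lambda\ddot\psi$. Derivatives are treated in the same way, because all derivatives of $\lambda$ are $O(\lambda)$ and $t_\nn$ is independent of $y$. The last assertion follows from $\lambda\ge1$ and from $\ell\gtrsim T$ on $[0,t_\nn]$.
\end{proof}

In general $\Theta_\nn$ is only $O(\gamma)$, which would produce an echo of size $T\gamma$. We now construct the controls that remove it. Let $\xi^\circ=(-im\psi,ik\psi)$ be the principal part of $\xi$. Direct differentiation shows that, on an interval where $\lambda^2\dot\psi=C(y)$ is independent of time,
\begin{equation}\label{orr}
\ddot\xi^\circ=\frac{2iCU'}{k}\,\ba\big(U'(t-t_\nn)\big).
\end{equation}
Let $\zeta(t)$ be a cutoff that rises from $0$ to $1$ on $[T/(4D),T/(2D)]$. A \emph{kick of strength $c(y)$} in an interior mode is the field \eqref{stream} with $f=0$ and
$$\lambda^2\dot\psi=\frac{k\,c(y)\zeta(t)}{2it_\nn}.$$
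Suppose that $c$ and its derivatives are $O(\gamma/\epsilon)$. Then $\psi\in\epsilon^{-1}\gamma\Psi$. The first term of \eqref{second} lies in $\epsilon^{-1}\gamma\CB$ and is supported outside $I_\nn$. Hence $\bar\CL$ of the kick is an error of size $\gamma/\kappa$.

By conjugation it suffices to discuss modes with $j>0$.

\begin{lem}\label{lem:kick}
Place kicks of strengths $c_{\nn'}=O(\gamma/\epsilon)$ in interior modes, and compute $G$ from the source $\epsilon\bar\rho r\ddot\xi^\circ$. For $k\ge j>0$ and $t\in I_\nn$,
\begin{equation}\label{toeplitz}
\int_0^tG_\nn=-\frac\pi2\epsilon\bar\rho U'\sum_{k<k'\le k+d}\ \sum_{n'}(1-\nu)^{k'-k}\hat R(n-n')\,c_{(k',j,n')}+O(\gamma/T),
\end{equation}
and likewise for derivatives in $y$. Consequently, any values $\Theta_\nn=O(\gamma)$ in the interior modes can be canceled, up to $O(\gamma/T)$, by kicks of strength $O(\gamma/\epsilon)$.
\end{lem}

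\begin{proof}
Multiplication by $r$ sends the mode $(k',j,n')$ to the modes $(k,j,n)$ with $0<|k-k'|\le d$. The coefficient is
$$-\frac{(1-\nu)^{|k-k'|}\hat R(n-n')}{i(k-k')}.$$
Put $t'=t_{\nn'}$ and $c=c_{\nn'}$, and let $|c|$ denote a bound for $c$ and its derivatives. By \eqref{orr},
$$\int\ddot\xi_1^\circ\,dt=\frac{\pi c}{2t'}+O(|c|T^{-2}),\qquad \int\big(|t-t'||\ddot\xi_1^\circ|+|\ddot\xi_2^\circ|\big)dt\lesssim\frac{|c|}T.$$
Outside $I_{\nn'}$ we have $\ddot\xi^\circ=O(|c|T^{-3})$. If $k'<k$, the interval $I_{\nn'}$ lies after $I_\nn$, and the contribution is $O(\epsilon|c|/T)$. If $k'>k$, we may replace $m_\nn(t)$ by $m_\nn(t')=U'(k'-k)t'+O(1)$, with an error of the same order. This proves \eqref{toeplitz}.

A kick in $(k+1,j,n')$, together with $-(1-\nu)$ times the same strength in $(k,j,n')$, contributes to \eqref{toeplitz} only at the wave number $k$. The contributions to smaller wave numbers cancel, apart from a term of order $(1-\nu)^d$. Both modes are interior when $(k,j,n)$ is. Finally, convolution with $\hat R$ is inverted by the three Fourier coefficients of $1/R$.
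\end{proof}

\begin{lem}\label{lem:linear}
Let $(f,h)$ be an error of size $\gamma$ with $\int h_{\mathbf0}\,dy=0$. There is a field $(\xi,p)$ of size $\gamma/\epsilon$ such that $\CL(\xi,p)+(f,h)$ is an error of size $\gamma/\kappa$.

If $h=0$, then $\pa_1\xi_1+\pa_2\xi_2=0$, and $\xi_2$ has no modes with $k=0$. In that case the modes with $k\ne0$ are given by stream functions in $\epsilon^{-1}\gamma\Psi$, and those that are not interior by stream functions in $\gamma\Psi$.
\end{lem}

\begin{proof}
We discard errors of size $\gamma/\kappa$ as they appear. Let $\chi_\nn(t)\in\CA$ be a cutoff supported in $I_\nn$ and equal to one on its middle half.

\emph{Step 1: the divergence.} For $k\ne0$ take
$$\xi_1=-\frac{\chi_\nn h}{ik},\qquad \xi_2=-\frac{(1-\chi_\nn)h}{im}.$$
For $k=0$ and $\nn\ne\mathbf0$ take $\xi_2=-h/(im)$. These lie in $\gamma\CA$. The remaining divergence is $\kappa^{-1}\pa_y\xi_2$, which is discarded, and we add $\rho_0\ddot\xi\in\gamma\CB$ to $f$.

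For $\nn=\mathbf0$ take $\xi_2=-\kappa\int_{-1}^yh$ and $p=-\kappa\int_{-1}^y\bar\rho\ddot\xi_2$. This field has size $\kappa^2\gamma\le\gamma/\epsilon$. Its density term lies in $\epsilon\kappa\gamma\CB$ and is discarded.

\emph{Step 2: the large part of $f_2$.} In each interior mode, apply \eqref{stream} and Lemma \ref{lem:ode} to the source $(0,\chi_\nn f_2)$. This gives $\psi\in\epsilon^{-1}\gamma\Psi$. The last term of \eqref{second} is discarded, since the mode is interior. The density term lies in $\gamma\CB$ and is added to $f$. Now $G/\lambda\in\gamma\CB$ in all modes with $k\ne0$, and $\Theta_\nn=O(\gamma)$ in all interior modes.

\emph{Step 3: the echoes.} Add the kicks of Lemma \ref{lem:kick}, and add $\epsilon\bar\rho r\ddot\xi^\circ\in\gamma\CB$ to $f$. The rest of their density term lies in $\kappa^{-1}\gamma\CB$. Now $\Theta_\nn=O(\gamma/T)$.

\emph{Step 4: the remaining source.} For $k\ne0$, use \eqref{stream} and Lemma \ref{lem:ode}, which give $\psi\in\gamma\Psi$. For $k=0$, solve $\bar\rho\ddot\xi_1=-f_1$. Take $p=-f_2/(im)$ if $\nn\ne\mathbf0$, and $p=-\kappa\int_{-1}^yf_2$ if $\nn=\mathbf0$. What remains, including the density term, lies in $\kappa^{-1}\gamma\CB$.

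The sum of these fields satisfies $\xi\in\epsilon^{-1}\gamma\CA$ and $p\in\epsilon^{-1}\gamma\CB$, and $\CL(\xi,p)$ is an error of size $\gamma$. The last two components of $\CL$ therefore give $m\xi_2\in T^{1/2}\gamma\CA$ and $mp\in T^{1/2}\gamma\CB$. Division by $m$ yields the required bounds outside $I_\nn$.
\end{proof}

\subsection{The nonlinear solution}
\begin{proof}[\textbf{Proof of Proposition \ref{prop:echo}}]
Let $I_*=[T-T/(4D^2),T+1]$.

\emph{Step 1: the linear chain.} Expand $\Xi$ in the final modes $(j,j,jl)$, whose critical times are $T+l\varsigma$. By \eqref{orr}, $\Xi$ equals $\ddot\xi^\circ$ for suitable constant values $\lambda^2\dot\psi=O(\delta)$ in these modes. By \eqref{toeplitz}, kicks of strength $O(\mu)$ in the modes $(j+1,j,n)$ produce these values on $I_*$, up to $O(\delta/T)$. In every interior mode they produce $\Theta_\nn=O(\delta/T)$, since the sum in \eqref{toeplitz} is then zero.

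Apply Step 4 of Lemma \ref{lem:linear} to the source $\epsilon\bar\rho r\ddot\xi^\circ$ of these kicks. We obtain a field of size $\mu$ whose linear error has size $\delta/\kappa$ and third component zero. Then apply Lemma \ref{lem:linear} repeatedly, until the linear error has size $T^{-2}$. Call the result $(\xi^L,p^L)$. It has no modes with $j=0$, because multiplication by $r$ preserves $j$. Its stream functions lie in $\mu\Psi$, so
\begin{equation}\label{xi2L}
\dot\xi_2^L,\ \ddot\xi_2^L,\ \pa_2\ddot\xi_2^L\in\mu\CB.
\end{equation}
We claim that
\begin{equation}\label{lastpulse}
\ddot\xi^L-\Xi\in\kappa^{-1}\delta\CB\qquad\text{on }I_*.
\end{equation}
In the final modes, the first source $G$ is $O(\delta T^{-4})$ on $I_*$, so the first stream function gives $\Xi$ with this accuracy. All later corrections in these modes lie in $\kappa^{-1}\delta\Psi$. In the other modes, $\ddot\xi_2^L$ and $p^L$ lie in $T^{-1/2}\mu\CB$ on $I_*$. The first equation gives
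$$\bar\rho\ddot\xi_1^L=-\pa_1p^L-\epsilon\bar\rho r\ddot\xi_1^L$$
up to $T^{-2}\CB$. Using it once shows that these modes of $\ddot\xi_1^L$ lie in $\delta\CB$. Using it again improves this to $\epsilon\delta\CB$. This proves \eqref{lastpulse}.

\emph{Step 2: the nonlinear terms.} By Lemma \ref{lem:quad}, the full error of $(\xi^L,p^L)$ has size $T^{1/2}\mu^2\lesssim T^{-13/10}$. We continue to apply Lemma \ref{lem:linear}, now to the full error. Its integral condition holds because
$$[\xi_1,\xi_2]=\pa_2(\xi_2\pa_1\xi_1)-\pa_1(\xi_2\pa_2\xi_1).$$
Correcting an error of size $\gamma$ creates quadratic errors of size $T^{1/2}\mu\gamma/\epsilon\le\gamma/\kappa$. After finitely many steps the error is smaller than any prescribed power of $T$. We have $\xi=\xi^L+\xi^N$, where $\xi^N$ has size $T^{-5/4}$. The path $\tilde X$ is bounded by $T^{C_m}$ up to order $m$, with $C_m$ independent of the number of steps. It coincides with the shear flow for $t\le T/(4D)$.

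\emph{Step 3: coercivity.} We have
$$\rD_1=\kappa(\pa_1+[\,\cdot\,,\xi_2]),\qquad \rD_2=\kappa(\pa_2+[\xi_1,\cdot\,]),\qquad \rho_0(1+h)H_{ij}=\kappa^{-1}\rD_j(\rho_0\ddot\xi_i).$$
The bracket terms lie in $T\mu^2\CB$. Hence $H_{11}$ and $H_{21}$ are small. So is $H_{12}$, since $H_{12}-H_{21}$ is controlled by the curl of the residual. Using \eqref{xi2L} and $\pa_2(\rho_0\ddot\xi^N)\in T^{-1/4}\CB$, we obtain
$$H=(\pa_2\log\rho_0)\,\ddot\xi_2^L\,e_2\otimes e_2+H',\qquad \sup_\alpha\int\ell|H'|\,dt\lesssim T^{-1/4}.$$
Furthermore,
\begin{equation}\label{gradrho}
\pa_2\log\rho_0=\epsilon tU'Q(\kappa z)R(\kappa\varsigma U)(1+O(\epsilon))+O(1).
\end{equation}
Let $\chi_*$ be the cutoff $\chi_\nn$ of the final modes. By \eqref{lastpulse}, \eqref{gradrho} and $\Xi=O(\delta\ell^{-3})$,
\begin{equation}\label{late}
\sup_\alpha\int\ell\,\big|\chi_*(\pa_2\log\rho_0)\ddot\xi^L-\bE\big|\,dt\lesssim1/\kappa.
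\end{equation}

The earlier pulses are not small in this norm, but they oscillate in time. Put $\Gamma=(1-\chi_*)(\pa_2\log\rho_0)\dot\xi_2^L$. By \eqref{xi2L},
$$\int\ell\,\big|(1-\chi_*)(\pa_2\log\rho_0)\ddot\xi_2^L-\dot\Gamma\big|\,dt\lesssim\mu,\qquad \|\Gamma\|_{L^1_t}+\|\Gamma\|_{L^\infty_t}\lesssim\epsilon\mu=\delta.$$
For $Y\in H_0^1(0,T')$ we have $|Y(t)|^2\le(T'-t)\|\dot Y\|_{L^2}^2$, and
$$\Big|\int\dot\Gamma\,Y_2^2\,dt\Big|=2\Big|\int\Gamma\,Y_2\dot Y_2\,dt\Big|\lesssim\delta T^{1/2}\|\dot Y\|_{L^2}^2.$$
Together with \eqref{onesided}, these estimates show that $\tilde X$ is $(\frac78-o(1))$-coercive on $[0,T']$.

\emph{Step 4: the exact flow.} Apply Proposition \ref{prop:correct} with $s=N+5$ and with $L$ a large power of $T$. The number of steps in Step 2 is chosen after $L$. The resulting flow differs from $\tilde X$ in $C^s$ by as high a power of $1/T$ as we wish. We may therefore estimate the remaining quantities on $\tilde X$.

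Formula \eqref{out1} follows from \eqref{lastpulse} and \eqref{gradrho}, since $[\xi_1,\log\rho_0]\,\ddot\xi\in T\mu^2\CB$. Next,
$$\rD_1\dot X_i=\pa_1\dot\xi_i+[\dot\xi_i,\xi_2]-\delta_{i1}U'\pa_1\xi_2=O(T\mu^2).$$
By incompressibility $\rD_2\dot X_2$ has the same bound. The last entry of $\nabla\uu$ is determined by the vorticity, which satisfies
$$\dot\omega=\ddot X_1\rD_2\log\rho_0-\ddot X_2\rD_1\log\rho_0.$$
The second term has time integral $O(T\mu^2)$. In the first, the part cut off by $1-\chi_*$ has integral $O(\epsilon T\cdot\mu/T)$, and the rest is given by \eqref{late}. Thus $\omega=-U'+\int_{-\infty}^tE_1+O(1/\kappa)$, which proves \eqref{out2}. The classes $\CA$ and $\CB$ also control the time derivatives of these errors.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:arnold}}]
Take $\bA=\ba$, $\varsigma=1$, $\nu'=1$ and $T'=T$, with $\nu$ independent of $T$. Then $R=1$, and $a_2(s)\ge0$ for $s\le0$. By \eqref{poisson},
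$$(E_2)_-\le CB\nu(1+T-t)^{-3}\qquad(t\le T).$$
So \eqref{onesided} holds with $B=c/\nu$ for a small absolute constant $c$. By \eqref{out2},
$$(\omega+U')(T,X(T,\alpha))=\frac{\pi B}4\chi(y)\,\frac{Q(\kappa z)Q(\kappa z+\kappa TU(y))}{Q(0)^2}+o(1).$$
As $T\to\infty$, the two phases become equidistributed. Since $X(T)$ preserves area, the $L^p$ norm of $\omega(T)+U'$ is bounded below by $c_p\nu^{2/p-1}$, with $c_p>0$ independent of $N$ and $\nu$. Take $\nu=\frac12$ for $p=1$, and $\nu$ small for $p>2$. Condition \eqref{close} holds for large $T$.
\end{proof}

\section{Blow-up in finite time}\label{sec:blowup}

From now on $O(\cdot)$ has its usual meaning, and $Z(\tau)=\tau^2(1-\tau)$.

\subsection{Windows}
The following property will pass from each flow to the next.

\begin{Def}\label{def:window}
A flow on $[0,T]$ has a \emph{window} of length $\Delta\in(0,1]$ and accuracy $\theta$ if there is a continuous family of labels $\alpha_\beta$ and vectors $e_\beta$, $\beta\in[\frac1{100},1]$, with the following property. For $t=T+\Delta(\tau-\frac12)$, $0\le\tau\le\frac12$, the functions
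$$v(\tau)=F(t,\alpha_\beta)e_\beta,\qquad b(\tau)=\Delta^2\big(g(\alpha_\beta)\cdot e_\beta\big)\ddot X(t,\alpha_\beta)$$
satisfy
\begin{gather}
\big\||v|^2-Z^2\big\|_{C^0}+\|v\cdot b-\beta+ZZ''\|_{C^1}+\|v\wedge v'\|_{C^0}\le\theta,\label{W1}\\
|v\wedge b|\ge Z/\theta-1.\label{W2}
\end{gather}
The flow is \emph{$(M,K)$-admissible} if it is bounded by $K$ up to order $M$ and has a window of accuracy $(\log K)^{-28}$, with $\Delta\ge1/K$ and $\operatorname{dist}(\alpha_\beta,\pa\Omega)\ge1/K$.
\end{Def}

To create the first window we need some freedom in the pulse.

\begin{lem}\label{lem:pulse}
Put $\Phi(\bA)=\big(\int_{-\infty}^0A_1,\ A_1(0),\ A_1'(0)\big)$. Every vector in $\BR^3$ equals $\Phi(\bA)$ for a pulse with rational step such that $A_2(s)\ge\frac18(1-s)^{-3}$ for $s\le0$.
\end{lem}

\begin{proof}
On the span of the rational translates of $\ba$, let $\|\bA\|=\sup_{s\le0}(1-s)^3|A_2(s)|$. For rational $\sigma>0$ and $x=s-\sigma$, consider
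$$\ba(x+i)+\ba(x-i)=\Big(\frac{2(x^2-4)}{x^2(x^2+4)^2},\ \frac{-2x}{(x^2+4)^2}\Big).$$
This is the sum of the series $2\sum_n(-1)^n\ba^{(2n)}(x)/(2n)!$. By Cauchy's estimates the series converges for $s\le0$, in $\|\cdot\|$ and under $\Phi$, because the poles of $\ba$ are at distance at least $\sqrt{1+\sigma^2}$ from $x$. Each derivative is in turn a limit of finite differences.

As $\sigma\to0$, the seminorm of the displayed function stays bounded. The three components of $\Phi$ grow like $\sigma^{-1}$, $\sigma^{-2}$ and $\sigma^{-3}$. Hence no nonzero linear functional is bounded on the symmetric convex set $\Phi(\{\|\bA\|\le\frac18\})$, and this set is $\BR^3$. It remains to add a suitable element of $\{\|\bA\|\le\frac18\}$ to $\ba(s-1)$, whose second component is at least $\frac14(1-s)^{-3}$.
\end{proof}

\begin{prop}\label{prop:first}
For large $T$, the parameters in Proposition \ref{prop:echo} can be chosen so that the flow has a window of length $\Delta=(\log T)^{-30}$ and accuracy $C\Delta$, with all labels on the line $y=y_0$.
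\end{prop}

\begin{proof}
Take pulses $\bA^0,\bA^1$ from Lemma \ref{lem:pulse}, with a common step, such that $\Phi(\bA^0)=(0,0,-6)$ and $\Phi(\bA^1)=(0,2,0)$. Set
$$\bA=\bA^0+\Delta\bA^1,\qquad B=200A_2(0)\Delta^{-4},\qquad \nu=B^{-2},\qquad \nu'=\nu^4,\qquad T'=T+\Delta/2.$$
We fix $J$ so small that
$$\sum_lc_l\,a_2\big(U'(y)(t-T-l\varsigma)\big)\ge0\qquad\text{for }y\in J,\ t\le T',$$
when $T$ is large. This is possible by the lower bound in Lemma \ref{lem:pulse} and continuity in the weighted norm.

We check \eqref{onesided}. Let $\varphi=\kappa\varsigma U(y)$. If $\operatorname{dist}(\varphi,2\pi\mathbb Z)\ge\nu^2$, then $R(\varphi)\le C\nu^4R(0)$. Otherwise we may replace each factor $Q$ in \eqref{Xi} by $Q(\kappa z+\kappa TU)$, with an error at most $C\nu Q(0)$. In both cases \eqref{poisson} gives $(E_2)_-\le CB\nu\,\ell^{-3}$, and $B\nu\to0$.

On $y=y_0$ we have $\bE=\Lambda\bA(t-T)$, with $\Lambda=BQ(\kappa z)^2/Q(0)^2$. Choose $z$ continuously in $\beta$ so that $\Lambda=A_2(0)/(\beta\Delta^4)$. Choose $e_\beta$ so that $v(0)=-e_2/(\Lambda\Delta^3)$. The choice of $\bA$ gives
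$$A_1(\Delta\tau)=\Delta\big(Z''+O(\Delta)\big),\qquad \int_0^{\Delta\tau}\!\!\int_{-\infty}^sA_1=\Delta^3\big(Z+O(\Delta)\big).$$
We now use $v'=\Delta(\nabla\uu)v$ with \eqref{out2}, and $g\cdot e_\beta=\rD\log\rho_0\cdot v(0)$ with \eqref{out1}. In $C^1([0,\frac12])$ we obtain
$$v=\Big(Z+O(\Delta),\ -\frac{\beta\Delta}{A_2(0)}+O(\Delta^2)\Big),\qquad b=\Big(-Z''+O(\Delta),\ -\frac{A_2(0)}\Delta+O(1)\Big).$$
These formulas imply \eqref{W1} and \eqref{W2} with $\theta=C\Delta$.
\end{proof}

\subsection{The amplitude equation}
Let $X$ be an $(M,K)$-admissible flow with $M\ge10$ and $K$ large. For a fixed vector $e$ and $v=Fe$, formula \eqref{H} gives $Hv=\ddot v+(g\cdot e)\ddot X$. Therefore
\begin{equation}\label{D}
v\cdot(\pa_t^2-H)(wv)=\pa_t(|v|^2\dot w)-(g\cdot e)(v\cdot\ddot X)w=:\CD w.
\end{equation}
This is the equation for the amplitude of a short wave whose crests are parallel to $e$. In the window, $\CD W=0$ reads
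$$(\sfp W')'=\sfq W,\qquad \sfp=|v|^2,\quad \sfq=v\cdot b.$$
Put $\tau_0=(\log K)^{-2}$, so that $\theta=\tau_0^{14}$. On $[\tau_0,\frac12]$ the function $\sfp$ is comparable to $\tau^4$, and $|v\wedge b|\ge\tau_0^{-11}$. We take the solution with $W(\tau_0)>0$ and $W'(\tau_0)=0$. Then $S=\sfp W'/W$ solves
$$S'=\sfq-S^2/\sfp,\qquad S(\tau_0)=0.$$

\begin{lem}\label{lem:tune}
There are absolute constants $c,C>0$ such that the following holds for large $K$ and $0<\sigma\le K^{-C}$. For some $\beta$ and some $\tau_1\in[\frac1{20},\frac13]$, we have $-\sigma\le S\le1$ on $[\tau_0,\frac12]$, and
\begin{equation}\label{tuned}
S(\tau_1)=-\sigma,\qquad S'(\tau_1)=0,\qquad c\le S''(\tau_1)\le C.
\end{equation}
Moreover $W>0$, $|W'|\le C\tau_0^{-4}W$ and $W\le CW(\tau_1)$, and
\begin{equation}\label{growth}
W(\tau)\le CW(\tau')\ \ (\tau\le\tau'),\qquad W\le Ce^{-c/\tau_0}W(\tau_1)\ \ \text{on }[\tau_0,2\tau_0].
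\end{equation}
\end{lem}

\begin{proof}
The function $ZZ''=2\tau^2(1-\tau)(1-3\tau)$ has exactly one critical point in $(0,\frac12]$. It is a maximum, with value less than $\frac1{30}$. Also $ZZ''\le0$ on $[\frac13,\frac12]$, and $\int_0^{1/3}ZZ''=\frac2{405}$.

Since $S'\le\sfq$, we always have $S\le1$. The set of $\beta$ for which $S$ exists and exceeds $-\sigma$ on $[\tau_0,\frac12]$ is open. It contains $\beta=1$, for which $\sfq>0$. It does not contain $\beta=\frac1{100}$, for which we would have
$$S(\tfrac13)\le\tfrac1{300}-\tfrac2{405}+o(1)<-10^{-3}.$$
At a boundary point of this set, $S$ has minimum $-\sigma$, attained at some $\tau_1$.

On $[\tau_0,\frac1{20}]$ we have $\sfq\ge\frac1{300}$. Hence $S\ge0$ there, and $S(\frac1{20})\ge c$. So $\tau_1>\frac1{20}$. At $\tau_1$ we have $S'\le0$, which gives $\sfq(\tau_1)\le C\sigma^2$ and excludes $\tau_1\ge\frac13$. Thus $S'(\tau_1)=0$, $\sfq(\tau_1)=o(1)$, and
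$$0\le S''(\tau_1)=-(ZZ'')'(\tau_1)+o(1).$$
Suppose that $S''(\tau_1)\to0$ along a sequence with $K\to\infty$. Then $\tau_1$ tends to the maximum point of $ZZ''$, so $\sfq\ge-o(1)$ everywhere. The inequalities $S(\frac1{20})\ge c$ and $S'\ge-o(1)-CS^2$ then keep $S$ positive on $[\frac1{20},\frac12]$. This is a contradiction, and \eqref{tuned} follows.

On $[\tau_0,3\tau_0]$ we have $S'\ge\frac1{300}-C\tau_0^{-4}S^2$. Hence $S\ge c\tau_0^2$ and $W'/W\ge c\tau_0^{-2}$ on $[2\tau_0,3\tau_0]$. All the assertions about $W$ now follow from $W'/W=S/\sfp$.
\end{proof}

Note that $e^{-c/\tau_0}=e^{-c(\log K)^2}$ is smaller than every power of $1/K$.

\subsection{The next wave}
\begin{prop}\label{prop:step}
For every $N$ there are $M$, $K_0$ and $C_0$ with the following property. Let $X$ be $c$-coercive, $c\ge\frac12$, and $(M,K)$-admissible, $K\ge K_0$. Then there is a $(c-1/K)$-coercive flow $X^+$, with the same $\rho_0$, such that:
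\begin{itemize}
\item[(i)] $\|\dot X^+(0)-\dot X(0)\|_{C^N}\le1/K$;
\item[(ii)] $X^+$ has a window of accuracy $1/K$ whose time interval lies in that of the window of $X$, and whose length and distance from the walls are at least $K^{-C_0}$;
\item[(iii)] $\|X^+-\id\|_{C^m}\le(K+\|\rho_0\|_{C^{m'}})^{C_m}$ for every $m$, where $m'$ and $C_m$ depend only on $N$ and $m$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the leading term.} Apply Lemma \ref{lem:tune} with $\sigma=K^{-2C_1}$, where $C_1$ is a large absolute constant. Write $e=e_\beta$, $e^*=e^\perp/|e|^2$ and $v^*=Fe^*$, so that $v\wedge v^*=1$. By \eqref{W1}, $K^{-C}\le|e|\le K^C$. Define $\sfp_1$, $c_1$, $\eta$ and $\tau_2$ by
$$\sfp_1=\sfp(\tau_1),\qquad S''(\tau_1)=6c_1\sfp_1,\qquad \sigma=\tfrac13c_1\sfp_1\eta^2,\qquad \tau_2=\tau_1-\eta/3.$$
Then $\sfp_1$ and $c_1$ are comparable to $1$, and $\eta$ is comparable to $K^{-C_1}$. Normalize $W(\tau_2)=1$. Let $\sfs=-\operatorname{sgn}(v\wedge b)$, which is constant on $[\tau_0,\frac12]$, and put
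$$\Lambda_0=\frac{|v\wedge b|(\tau_1)}{c_1^2\sfp_1^2\eta^4}.$$

At the label $\alpha_\beta$, the solution of $(\sfp w')'-\sfq w=f$ with zero data at $\tau_0$ is
$$w=W\int_{\tau_0}^\tau\frac1{\sfp W^2}\int_{\tau_0}^{\tau'}Wf.$$
By \eqref{growth}, $|f|\le W$ implies $|w|+|w'|\le K^CW$. By a Neumann series, the same bound holds at all labels in a ball $\mathcal O$ of radius $K^{-C_2}$ about $\alpha_\beta$, for a large absolute $C_2$. By differentiating the equation, it extends to derivatives in $\tau$ and $\alpha$, with exponents depending on their order. In particular, the solution $w(\tau,\alpha)$ of $\CD w=0$ with the same data as $W$ satisfies
$$|w-W|+|w'-W'|\le W/K\qquad\text{on }\mathcal O.$$

Let $\phi(\vartheta)$ be periodic with mean zero, with $\phi'$ a multiple of a Poisson kernel minus its mean. We arrange that $\phi'(0)=1$, that $\phi'$ decreases on $[0,\pi]$, and that $\phi'\ge-K^{-C_3}$, where $C_3$ is a large absolute constant. Every derivative of $\phi$ is bounded by a power of $K$. Let $0\le\chi_1\le1$ be a cutoff in $\mathcal O$, equal to one on the ball of half the radius. Let $\zeta_1$ rise from $0$ to $1$ on $[\tau_0,2\tau_0]$. We set
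$$A_1=100\,\sfs\,\Lambda_0\,\chi_1(\alpha)\zeta_1(\tau)w(\tau,\alpha)\phi(\vartheta).$$
By \eqref{growth}, $\CD A_1$ is smaller than every power of $1/K$.

\emph{Step 2: the expansion.} The map $X+Y$ is a flow if, for some $q$,
\begin{equation}\label{pert}
\rho_0F^T(\ddot Y-HY)+\nabla q=-\rho_0(\nabla Y)^T\ddot Y,\qquad \dv(F^{-1}Y)=-\det\nabla Y;
\end{equation}
see \eqref{fixed}. With a large frequency $k$, we take
$$(Y,q)=\sum_{n\ge1}k^{-n}(Y_n,q_n)(t,\alpha,\vartheta),\qquad \vartheta=k\,e^\perp\cdot(\alpha-\alpha_\beta).$$
Write $Y_n=A_nv+A_n^*v^*+\bar Y_n$, where $A_n$ and $A_n^*$ have mean zero in $\vartheta$, and $\bar Y_n$ is independent of $\vartheta$. The coefficients of $k^{-n}$ in \eqref{pert} are
\begin{align}
&\rho_0F^T(\ddot Y_n-HY_n)+\nabla q_n+e^\perp\pa_\vartheta q_{n+1}\notag\\
&\qquad=-\rho_0\sum_{i+j=n}(\nabla Y_i)^T\ddot Y_j-\rho_0e^\perp\sum_{i+j=n+1}\pa_\vartheta Y_i\cdot\ddot Y_j,\label{hier1}\\
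&\dv(F^{-1}Y_n)+\pa_\vartheta A_{n+1}^*\notag\\
&\qquad=-\sum_{i+j=n}\pa_zY_i\wedge\pa_yY_j-\sum_{i+j=n+1}(e\cdot\nabla Y_i)\wedge\pa_\vartheta Y_j.\label{hier2}
\end{align}
We start from $Y_1=A_1v$ and $q_1=0$. Suppose that $Y_1,\dots,Y_{n-1}$, $A_n^*$ and the oscillating part of $q_n$ are known. We proceed in three stages.
\begin{itemize}
\item[(a)] By \eqref{D}, the oscillating part of the scalar product of \eqref{hier1} with $e$ is an equation $\CD A_n=f_n$ with known $f_n$. We solve it with zero data at $\tau_0$.
\item[(b)] We average \eqref{hier1} and \eqref{hier2} in $\vartheta$. On the right, $\bar Y_n$ occurs only multiplied by $\pa_\vartheta Y_1$, and so drops out. Lemma \ref{lem:bvp} gives $\bar Y_n$ and the mean of $q_n$. Its integral condition holds because a Jacobian determinant is a divergence. The sources vanish at $t=0$, so $\bar Y_n(0)=0$.
\item[(c)] The remaining oscillating equations give $A_{n+1}^*$ and the oscillating part of $q_{n+1}$ by integration in $\vartheta$.
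\end{itemize}
For $n=1$, equation (a) holds up to the error $\CD A_1$. The sources in (b) vanish because $\phi\phi'$ has mean zero, which agrees with $\bar Y_1=0$.

Every oscillating source contains at least one oscillating factor, and $W\le C$. By induction, the oscillating terms are supported in $\mathcal O\cap\{\tau\ge\tau_0\}$ and are bounded by $K^CW$, while the means are bounded by $K^C$. The same holds for any fixed number of derivatives. Here $C$, and the number $M$ of derivatives of $X$ that are used, depend only on $n$ and on that number.

Take $s=N+5$ in Proposition \ref{prop:correct}, with its constants $s'$ and $C(s)$. Fix $n_0>s'C(s)+s'+10$, and then $M$. Finally let $k=K^{C_4}$, with $C_4$ so large that all the bounds $K^C$ above are at most $k^{1/10}$. Let $\tilde X$ be $X$ plus the expansion truncated at order $n_0$. It is bounded by $L=k^{s'}$ up to order $s'$. For large $K$,
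$$\|\CR(\tilde X)\|_{C^{s'}}\le k^{s'+4-n_0}+k^{s'+4}e^{-c/\tau_0}\le L^{-C(s)}.$$

\emph{Step 3: coercivity and correction.} Put $\lambda=\pa_\vartheta A_1$. Then
\begin{equation}\label{newF}
\nabla\tilde X=F+\lambda\,v\otimes e^\perp+O(k^{-1/2}),\qquad \pa_t^2\tilde X=\ddot X+O(k^{-1/2}),
\end{equation}
also after two time derivatives. Where $\zeta_1=1$, the vector $(\pa_t^2-H)(\lambda v)$ is orthogonal to $v$, by \eqref{D}. Inserting \eqref{newF} into \eqref{H} and using $F^{-T}e^\perp=v^\perp$, we find there
$$\tilde H=H+\Delta^{-2}\big(2\lambda'\,v\wedge v'-\lambda\,v\wedge b\big)\frac{v^\perp\otimes v^\perp}{|v|^2}+O(k^{-1/4}).$$
Where $\zeta_1\neq1$, we have $\tilde H=H+O(k^{-1/4})$ by \eqref{growth}. The expression in parentheses equals
$$100\Lambda_0\chi_1\phi'\big(w|v\wedge b|+2\sfs\,w'\,v\wedge v'\big).$$
Its last factor is positive, because $|w'|\le C\tau_0^{-4}w$, $|v\wedge v'|\le1$ and $|v\wedge b|\ge\frac12\tau_0^{-11}$ on $\mathcal O$. Since $\phi'\ge-K^{-C_3}$, we get $\tilde H\ge H-K^{-4}$ as quadratic forms. As $T\le K$, the path $\tilde X$ is $(c-K^{-2})$-coercive.

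Proposition \ref{prop:correct} now gives a $(c-1/K)$-coercive flow $X^+$ that satisfies (iii) and \eqref{newF}. At $t=0$ only the means $k^{-n}\bar Y_n$, $n\ge2$, and the correction contribute to the velocity. This proves (i).

\emph{Step 4: the new window.} Write $\tau=\tau_2+\eta\hat\tau$ with $0\le\hat\tau\le\frac12$, and restrict $X^+$ to the times up to $\hat\tau=\frac12$. In this step $Z$ is evaluated at $\hat\tau$. The symbol $\mathcal E$ denotes any quantity that is $O(K^C\eta)$ in $C^1(d\hat\tau)$, with $C$ absolute and independent of $C_1$. Taylor's formula and \eqref{tuned} give
$$S=-c_1\sfp_1\eta^2(Z'+\mathcal E),\qquad W=1-c_1\eta^3(Z+\mathcal E),\qquad \sfq=-c_1\sfp_1\eta(Z''+\mathcal E).$$

For $\hat\beta\in[\frac1{100},1]$, choose $\vartheta\in[0,\pi]$ with $100\phi'(\vartheta)=1/\hat\beta$, and take the label $\alpha_\beta+\vartheta e^*/k$. It depends continuously on $\hat\beta$. Up to errors $O(k^{-1/2})$, which are absorbed below, all slowly varying quantities may be evaluated at $\alpha_\beta$. In particular $\lambda=\sfs\Lambda W$, with $\Lambda=\Lambda_0/\hat\beta$. Define
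$$\hat e=\gamma\,(e^*-\sfs\Lambda e),\qquad \gamma=-\frac{\sfs}{\Lambda c_1\eta^3\sqrt{\sfp_1}}=O(\eta).$$
By \eqref{newF}, the functions in Definition \ref{def:window}, for the length $\eta\Delta$, are
\begin{align*}
\hat v&=\gamma\big(v^*+\sfs\Lambda(W-1)v\big)=\gamma v^*+\frac{Z+\mathcal E}{\sqrt{\sfp_1}}\,v,\\
\hat b&=\frac{b}{c_1\eta\sqrt{\sfp_1}}+\eta^2\mathcal E.
\end{align*}
Since $v=v(\tau_1)+\mathcal E$, we have $|\hat v|^2=Z^2+\mathcal E$ and $\hat v\wedge\pa_{\hat\tau}\hat v=O(K^C\eta)$. The identity $v\wedge v^*=1$ gives
$$v^*\cdot b=\frac{v\wedge b+(v\cdot v^*)\sfq}{\sfp}=\frac{(v\wedge b)(\tau_1)}{\sfp_1}+\mathcal E.$$
Consequently
\begin{align*}
\hat v\cdot\hat b&=\frac{|v\wedge b|(\tau_1)}{\Lambda c_1^2\sfp_1^2\eta^4}+\frac{Z\sfq}{c_1\sfp_1\eta}+\mathcal E=\hat\beta-ZZ''+\mathcal E,\\
\hat v\wedge\hat b&=\frac{(v\wedge b)(\tau_1)}{c_1\sfp_1\eta}\,(Z+\mathcal E).
\end{align*}
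For $C_1$ large, \eqref{W1} and \eqref{W2} hold with $\theta=1/K$. This proves (ii).
\end{proof}

\subsection{The limiting initial data}
\begin{proof}[\textbf{Proof of Theorem \ref{thm:blowup}}]
If $U$ is constant, we first add a small multiple of $y$ to it. So assume that $U$ is nonconstant. Let $X^1$ be the flow of Proposition \ref{prop:first}, with $T=\varepsilon^{-45}$ and $\varepsilon$ small. Its data satisfy \eqref{close} with $\varepsilon/2$ in place of $\varepsilon$.

Let $M=M(N)$ be as in Proposition \ref{prop:step}, and let $m'$ correspond to $m=M$ in (iii). Choose a power $K_1=T^C$ that bounds $X^1$ up to order $M$ and exceeds $\|\rho_0\|_{C^{m'}}$. For large $T$ we have $K_1\ge K_0(N)$, and $X^1$ is $(M,K_1)$-admissible. By (ii) and (iii), Proposition \ref{prop:step} turns an $(M,K_n)$-admissible flow $X^n$ into an $(M,K_{n+1})$-admissible flow $X^{n+1}$. Here $K_{n+1}\ge K_n^2$ is a fixed power of $K_n$. The total loss of coercivity is at most $\sum1/K_n\le\frac14$, so the iteration continues indefinitely.

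The density $\rho_0$ is the same smooth function at every step, and (iii) holds for every $m$. Once $K_n$ exceeds a threshold depending on $N$ and $\rho_0$, the next flow is therefore also $(M(N+1),K_{n+1})$-admissible, if $K_{n+1}$ is taken to be a larger power of $K_n$. From then on we apply the proposition with $N+1$. Repeating this, we let the order in (i) tend to infinity. The initial velocities converge in $C^\infty$ to a field $\uu_0$, and $(\rho_0,\uu_0)$ satisfies \eqref{close}.

Let $(\rho^n,\uu^n,P^n)$ be the solution associated with $X^n$. It is defined up to a time $T_n\le T+1$. In its window,
$$b=-\Delta^2(\nabla\log\rho^n\cdot v)\,\frac{\nabla P^n}{\rho^n}.$$
At $\tau=\frac12$ we have $|v|\le1$, and $|v\wedge b|\to\infty$ by \eqref{W2}. Hence
\begin{equation}\label{unbounded}
\|\nabla\rho^n(T_n)\|_{L^\infty}\|\nabla P^n(T_n)\|_{L^\infty}\to\infty.
\end{equation}

Suppose that the solution with data $(\rho_0,\uu_0)$ were smooth on $[0,T+1]$. The pressure solves
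$$\dv(\rho^{-1}\nabla P)=-\operatorname{tr}(\nabla\uu)^2,\qquad \pa_yP|_{y=\pm1}=0.$$
Thus $\nabla P\in H^3$ is a locally Lipschitz function of $(\rho,\uu)\in H^3$. Let $e_n$ be the $H^3$ distance between $(\rho^n,\uu^n)$ and this solution. The usual energy estimate gives $\dot e_n\le Ce_n$ as long as $e_n\le1$, with $C$ independent of $n$. Since $e_n(0)\to0$, the functions $\rho^n$ and $\nabla P^n$ stay bounded in $H^3$ on $[0,T_n]$. This contradicts \eqref{unbounded}. Hence $T^*\le T+1$, which is less than $\varepsilon^{-50}$ for small $\varepsilon$, also after undoing the normalization of $U$.
\end{proof}

\appendix
\section{Appendix}

We prove Proposition \ref{prop:correct}. Let $\|\cdot\|_{a,b}$ be the norm of $H^a(0,T;H^b(\Omega))$, and let $\Delta_N^{-1}$ be the inverse of the Neumann Laplacian.

\begin{lem}\label{lem:bvp}
For integers $a\ge0$ and $b\ge1$ there are $r$ and $C$ with the following property. Let $X$ be a $\frac18$-coercive path with $\det F=1$, bounded by $L\ge2$ up to order $r$. If $\int_\Omega h=0$ at each time, the problem
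$$\BP\big(\rho_0F^T(\ddot Y-H^TY)\big)=\BP f,\qquad \dv(F^{-1}Y)=h,$$
with $Y_2=0$ on the walls and $Y=F\nabla\Delta_N^{-1}h$ at $t=0$ and $t=T$, has a unique solution. It satisfies
$$\|Y\|_{a+2,b}\le L^C\big(\|\BP f\|_{a,b}+\|h\|_{a+2,b-1}\big).$$
\end{lem}

\begin{proof}
On the walls $F_{21}=0$, so $Y$ is tangent exactly when $F^{-1}Y$ is. Subtracting $F\nabla\Delta_N^{-1}h$, we may assume $h=0$. Then $Y=F\xi$, where $\xi$ is divergence free, tangent to the walls and zero at both ends of the time interval. On such fields in $H_0^1(0,T;L^2)$, the form
$$\int_0^T\!\!\int_\Omega\rho_0\big(\pa_t(F\xi)\cdot\pa_t(F\xi')+H^TF\xi\cdot F\xi'\big)$$
is bounded and coercive, with constants $L^{\pm C}$. The Lax--Milgram lemma gives a unique weak solution.

Write $\xi=\nabla^\perp\psi$, and regard $\psi$ as a function of $\alpha$ with values in $V=H_0^1(0,T)$. It is constant on each wall and solves
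$$\dv(\mathcal M(\alpha)\nabla\psi)=\curl\BP f.$$
The operator $\mathcal M(\alpha):V^2\to(V^*)^2$ depends smoothly on $\alpha$. It is coercive for each $\alpha$, because coercivity was assumed particle by particle. The standard proof of elliptic regularity therefore applies. Difference quotients in $z$ control the tangential derivatives, and the equation is solved for $\pa_y^2\psi$ by inverting $\mathcal M_{22}(\alpha)$. This bounds $\psi$ in $H^{b+1}(\Omega;V)$, and hence $\|\xi\|_{1,b}$, with a polynomial constant.

Finally, the equation expresses $\BP(\rho_0F^TF\ddot\xi)$ through $\BP f$, $\xi$ and $\dot\xi$. The operator $\BP\rho_0F^TF$ is invertible on tangent divergence-free fields in $H^b$, by the same argument with scalar $\psi$. Differentiating in time gives the remaining derivatives.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:correct}}]
Put $b=s+10$. Let $r\geq b$ be given by Lemma \ref{lem:bvp} with $a=b$, and take $s'=r+10$. Below, ``small'' means at most $L^{-C'}$, where $C'$ can be made as large as needed by increasing $C$.

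\emph{Step 1: smoothing and area preservation.} Extend $\tilde X-\id$ and mollify it at a scale that is a large negative power of $L$. Restore the wall condition by subtracting a function affine in $y$. Restore the initial condition by subtracting the error at $t=0$. The change is small in $C^{s'-1}$, and now every $C^m$ norm is at most $L^{C_m}$.

The Jacobian $\mathsf J$ of the new path has mean one and is close to one. Following Moser \cite{Moser}, we compose the path on the right with the time-one map in $\sigma$ of the vector field
$$\frac{\nabla\Delta_N^{-1}(1-\mathsf J)}{1-\sigma+\sigma\mathsf J}.$$
This field is small in $C^{s'-3}$, tangent to the walls, and zero at $t=0$. We obtain an area-preserving path $X^0$, whose distance from $\tilde X$ in $C^{s'-3}$ is small. Its residual is small, and all its $C^m$ norms are still polynomial in $L$.

\emph{Step 2: the fixed point.} Let $F$ and $H$ belong to $X^0$. We have
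$$\rho_0(\nabla Y)^T\ddot X^0=\nabla(\rho_0Y\cdot\ddot X^0)-\rho_0F^TH^TY.$$
Therefore $\CR(X^0+Y)=0$ is equivalent to
\begin{equation}\label{fixed}
\begin{aligned}
\BP\big(\rho_0F^T(\ddot Y-H^TY)\big)&=-\BP(\rho_0F^T\ddot X^0)-\BP\big(\rho_0(\nabla Y)^T\ddot Y\big),\\
\dv(F^{-1}Y)&=-\det\nabla Y.
\end{aligned}
\end{equation}
We seek $Y$ with $Y_2=0$ on the walls and $Y(0)=Y(T)=0$. For such $Y$, the function $\det\nabla Y$ has mean zero and vanishes at $t=0,T$.

No derivative is lost in \eqref{fixed}. Indeed, $\|\BP f\|_{H^b}\le C(\|f\|_{L^2}+\|\curl f\|_{H^{b-1}})$, and the curl of the quadratic term is $\sum_j\{\rho_0\ddot Y_j,Y_j\}$. Hence
$$\|\BP(\rho_0(\nabla Y)^T\ddot Y)\|_{b,b}+\|\det\nabla Y\|_{b+2,b-1}\le L^{C''}\|Y\|_{b+2,b}^2,$$
with $C''$ depending only on $s$, and there is a corresponding bound for differences. Lemma \ref{lem:bvp} and the contraction principle give a solution with $\|Y\|_{b+2,b}$ small. Then $X=X^0+Y$ has the stated distance from $\tilde X$. The change in $H$ is small, so $X$ is $(c-1/L)$-coercive.

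\emph{Step 3: higher derivatives.} As in \cite{EM}, the translates of $Y$ in $z$ solve \eqref{fixed} with translated coefficients. These coefficients are smooth, so the fixed point depends smoothly on the translation. Thus $\|\pa_z^jY\|_{b+2,b}<\infty$ for every $j$. Differentiate \eqref{fixed} $j$ times in $z$ and apply Lemma \ref{lem:bvp}. The terms on the right that contain $\pa_z^jY$ have a small factor $Y$, and are absorbed as in the contraction. The other terms involve fewer derivatives. By induction, these norms obey bounds of the form \eqref{allorders}.

For the normal derivatives put $v=\pa_zX$. Since $\det\nabla X=1$, we can write $\pa_yX=v^*+Av$ with $v^*=v^\perp/|v|^2$. The identity $\sum_j\{\rho_0\ddot X_j,X_j\}=0$ becomes
$$\pa_t(|v|^2\dot A)-g_1(v\cdot\ddot X)A=(\ddot v+g_1\ddot X)\cdot v^*-\ddot v^*\cdot v-g_2\,v\cdot\ddot X.$$
The values of $A$ at $t=0,T$ are those for $X^0$. By \eqref{D} and coercivity, this Dirichlet problem in time has a polynomially bounded inverse. So $\pa_yX(\cdot,\alpha)\in H^2(0,T)$ is a smooth function of $\alpha$, $X(\cdot,\alpha)$ and $\pa_zX(\cdot,\alpha)$, with polynomially bounded derivatives. Induction on the number of $y$ derivatives now bounds all spatial derivatives of $X$ and $\dot X$.

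Finally, $\ddot X=-(\nabla P/\rho)\circ X$, where $P$ solves the Neumann problem in the proof of Theorem \ref{thm:blowup}. Repeated differentiation in time gives the remaining derivatives, again with polynomial bounds. Hence $X$ is smooth and satisfies \eqref{allorders}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHMR} H.~D.~I. Abarbanel, D.~D. Holm, J.~E. Marsden and T.~S. Ratiu, Nonlinear stability analysis of stratified fluid equilibria, \emph{Philos. Trans. Roy. Soc. London Ser. A} 318 (1986).

\bibitem{AB} L. Alp\"oge and T. Buckmaster, Blowup for the Boussinesq equations with smooth forcing, preprint, 2026.

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M.~P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{Arnold} V.~I. Arnold, Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid, \emph{Dokl. Akad. Nauk SSSR} 162 (1965).

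\bibitem{Bed} J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, \emph{Tunis. J. Math.} 3 (2021).

\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 122 (2015).

\bibitem{BV} H. Beir\~ao da Veiga and A. Valli, Existence of $C^\infty$ solutions of the Euler equations for nonhomogeneous fluids, \emph{Comm. Partial Differential Equations} 5 (1980).

\bibitem{CHX} Chen, Hou and Xiang, On finite-time blow-up of the 2D inviscid Boussinesq equations, preprint, 2026; as described in \cite{SWZ}.

\bibitem{CWZZ} Q. Chen, D. Wei, P. Zhang and Z. Zhang, Nonlinear inviscid damping for 2-D inhomogeneous incompressible Euler equations, \emph{J. Eur. Math. Soc.} (2025).

\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente and L. Mart\'inez-Zoroa, Vorticity blow-up for the 2D incompressible non-homogeneous Euler equations with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}$ force, arXiv:2605.29866.

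\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force, arXiv:2309.08495.

\bibitem{DM} Y. Deng and N. Masmoudi, Long-time instability of the Couette flow in low Gevrey spaces, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{DZ} Y. Deng and C. Zillinger, Echo chains as a linear mechanism: norm inflation, modified exponents and asymptotics, arXiv:1910.12914.

\bibitem{EM} D.~G. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, \emph{Ann. of Math.} 92 (1970).

\bibitem{Moser} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).

\bibitem{OpenAI} OpenAI, Finite time blowup for the Euler equation, preprint, 2026.

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.

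\bibitem{ZZ} Q. Zhao and W. Zhao, Traveling waves near shear flows for the inhomogeneous Euler equations with non-constant density, arXiv:2602.00824.

\bibitem{Zhao} W. Zhao, Inviscid damping of monotone shear flows for 2D inhomogeneous Euler equation with non-constant density in a finite channel, arXiv:2304.09841.

\bibitem{Zheng} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.

\bibitem{Zil} C. Zillinger, On echo chains in the linearized Boussinesq equations around traveling waves, arXiv:2103.15441.

\end{thebibliography}

\end{document}
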